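\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Hilb}{\mathcal{H}}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\op}{\operatorname}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\con}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tw}{\mathbin{\natural}}

\begin{document}

\title{Quantization and symplectic actions of Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

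\begin{abstract}
We prove that a group with Kazhdan's property (T) has no non-trivial Hamiltonian action on a symplectic torus, whatever its dimension. The same holds for nilmanifolds, products of surfaces of positive genus, ball quotients and a general class of symplectically aspherical manifolds. On these manifolds, this extends to cocompact lattices of higher rank the theorem proved by Polterovich for non-uniform ones. More generally, $C^1$ symplectic actions with finite outer action on the fundamental group are finite. The proof quantizes the action on the universal cover and varies the Planck constant continuously.
\end{abstract}

\section{Introduction}

The Zimmer program predicts that the actions of higher rank lattices on closed manifolds come from algebraic constructions, see \cite{Fi}. In symplectic geometry there are two basic ones. A lattice may act linearly on a torus, or it may map to a compact Lie group and act on a coadjoint orbit. The first kind of action is visible on the fundamental group, and the second one requires spheres of non-zero symplectic area. So one expects that only finite actions remain when both mechanisms are excluded.

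Polterovich \cite{Po} proved in 2002 that this is so for Hamiltonian actions of non-uniform lattices such as $\op{SL}_3(\Z)$. His argument uses the distortion of unipotent elements. Cocompact lattices have no such elements, and to our knowledge the problem has remained open for them, even on tori, unless the dimension is small compared to the rank.

We solve it here for tori and many other aspherical manifolds. The only property of the group that we need is property (T), and our tool is the quantization of symplectomorphisms.

\subsection{Aspherical manifolds}

Throughout, $(M,\om)$ is a closed connected symplectic manifold of dimension $2n$. We assume that it is {\em symplectically aspherical}, that is, both $[\om]$ and $c_1(M)$ vanish on $\pi_2(M)$. We denote by $N$ its universal cover, by $\La\simeq\pi_1(M)$ the deck group and by $\mu=\om^n/n!$ the Liouville measure. A {\em Kazhdan group} is a discrete group with property (T). Lattices in simple Lie groups with finite center and real rank at least two are examples, and so are many hyperbolic groups.

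Two conditions on $\La$ will be used. A countable group has the {\em Haagerup property} if it has a unitary representation with almost invariant vectors whose matrix coefficients vanish at infinity. This holds for amenable groups, surface groups and lattices of $\op{SU}(m,1)$ \cite{CCJJV}. We say that $\La$ is {\em poly-Haagerup} if it has a finite subnormal series whose quotients have this property.

The group $\La$ is {\em exact}, or has property A, if for any finite $E\subset\La$ and any $\eta>0$, there exist a finite $E'\subset\La$ and unit vectors $\zeta_\ga\in\ell^2(\La,\R)$, $\ga\in\La$, such that
\begin{equation}\label{eq:A}
\op{supp}\zeta_\ga\subset\ga E',\qquad \langle\zeta_\ga,\zeta_{\ga'}\rangle\geqslant1-\eta\quad\text{when }\ga^{-1}\ga'\in E.
\end{equation}
Amenable, linear and hyperbolic groups are exact, and exactness is stable under extensions, see \cite[Chapter 5]{BO}.

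\subsection{The results}

\begin{thm}\label{th:main}
Assume that $\pi_1(M)$ is exact and poly-Haagerup. Let $\Ga$ be a Kazhdan group acting on $M$ by $C^1$ symplectomorphisms. If the image of $\Ga$ in $\op{Out}(\pi_1M)$ is finite, then the action factors through a finite group. In particular, every homomorphism $\Ga\to\op{Ham}(M,\om)$ is trivial.
\end{thm}

The last assertion follows from the first one because $\op{Ham}(M,\om)$ is torsion free \cite{Po,AS}. The theorem applies, for any symplectic form, to tori, to quotients of simply connected solvable groups by lattices, to iterated bundles of surfaces of positive genus, to compact ball quotients, and to products of these.

For instance, a symplectic action of a Kazhdan group on $\T^{2n}$ is finite as soon as its linear part is finite. On a ball quotient of complex dimension at least two, $\op{Out}(\pi_1M)$ is finite by Mostow rigidity, so all the symplectic actions of Kazhdan groups are finite.

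For lattices, we can also treat all hyperbolic fundamental groups.

\begin{thm}\label{th:lattice}
The conclusions of Theorem \ref{th:main} hold when $\pi_1(M)$ is Gromov hyperbolic and $\Ga$ is a lattice in a connected simple Lie group with finite center and real rank at least two.
\end{thm}

Both results follow from the next one.

\begin{thm}\label{th:criterion}
Assume that $\La$ is exact. Let $\Ga$ be a Kazhdan group of $C^1$ symplectomorphisms of $N$ commuting with $\La$. If $\Ga$ preserves a measurable set $F$ with $0<\mu(F)<\infty$, then $\Ga$ is finite.
\end{thm}

We do not know how to produce $F$ in general. So the problem remains open for some aspherical manifolds, for example when $\pi_1(M)$ is itself a Kazhdan lattice of higher rank.

\subsection{Discussion}

On a compact phase space, the inverse $k$ of the Planck constant takes discrete values. On $N$ the symplectic form is exact, so every real $k$ is allowed. We will attach to each $g\in\Ga$ operators $U_k(g)$ such that
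\[ \|U_k(g)U_k(h)-U_k(gh)\|\to0\qquad\text{as }k\to\infty. \]
This convergence holds in operator norm, so the spectral gap given by property (T) survives for all $k$ larger than some $k_0$.

Imagine that the $U_k$ were true representations. Because of the gap, a finite dimensional irreducible component could neither appear nor disappear when $k$ varies. The components seen in the semiclassical limit would thus be present at $k=k_0$. Exactness and periodicity allow us to move them to a fixed compact subset of $N$, which at level $k_0$ carries a bounded number of states. Their dimension would then be bounded, and this is incompatible with infinite classical orbits.

The actual proof follows this scheme, with the components replaced by approximate intertwiners between $U_k$ and $U_l$. The set $F$ provides such an intertwiner for $k=l$, and we follow it down to $k=k_0$.

\subsection{Comparison with earlier results}

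Polterovich \cite{Po} shows with Floer theory that Hamiltonian diffeomorphisms are not exponentially distorted when $\pi_2(M)=0$. Gal and K\k{e}dra \cite{GK} gave a cocycle version of this method. Franks and Handel \cite{FH} treated the area preserving actions of many non-uniform lattices on all closed surfaces. Cocompact lattices are covered by the work of Brown, Fisher and Hurtado \cite{BFH}, and in the $C^1$ category by Brown, Damjanovi\'c and Zhang \cite{BDZ}. These two papers need no symplectic form, but they bound the dimension of the manifold in terms of the Lie group. Our results have no restriction on the dimension.

The idea of studying Hamiltonian group actions through asymptotic representations is due to Charles and Polterovich \cite{CP}. They work with integral $k$ and relate these actions to approximation and stability properties of groups in Schatten norms. We need no stability theorem. The new ingredient is the deformation in $k$.

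Quantizing a map by compressing its prequantum lift goes back to Zelditch \cite{Ze}. We fix the amplitude with a lift to half-forms, as in \cite{Ch07,CLF}, and our symbols are similar to those of \cite{Ch24}. We give a direct construction, because we need $C^1$ maps, a non-compact manifold and real $k$. The persistence of spectral gaps when a magnetic field varies is familiar from the quantum Hall effect, see \cite{Be}. Lemma \ref{lm:local} is the operator norm localization property of \cite{CTWY,Sa}. Lemma \ref{lm:haagerup} is a known form of cocycle rigidity, see \cite[Chapter 9]{Zi} and \cite{Jo}.

\subsection{Outline of the paper}

In Section \ref{sec:lifts} we lift symplectomorphisms to the prequantum and half-form bundles. The operators $U_k(g)$ are constructed in Section \ref{sec:quant}, except for a kernel computation which is done in Section \ref{sec:calculus}. Section \ref{sec:deform} contains the deformation argument, and the three theorems are deduced in Section \ref{sec:proofs}. The appendix shows on an example why asphericity and compactness are both needed.

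\section{Lifts of symplectomorphisms}\label{sec:lifts}

\subsection{Linear preliminaries}

We recall some standard facts, for which we refer to \cite{Fo}. Let $(E,\om)$ be a symplectic vector space of dimension $2n$, with its Liouville measure. Its Schr\"odinger representation is an irreducible family of unitary operators $W(u)$, $u\in E$, such that $W(u)W(v)=e^{\frac i2\om(v,u)}W(u+v)$. For $f\in L^1(E)$, set $W(f)=(2\pi)^{-n}\int f(u)W(u)\,du$. The map $f\mapsto W(f)$ is injective and $W(f)W(f')=W(f\tw f')$, where
\begin{equation}\label{eq:twisted}
(f\tw f')(w)=(2\pi)^{-n}\int_E f(w-v)f'(v)\,e^{\frac i2\om(v,w)}\,dv.
\end{equation}
The metaplectic group acts unitarily on the same space, and an element lying over $g\in\op{Sp}(E)$ conjugates $W(u)$ into $W(gu)$.

For a compatible complex structure $j$, let $p_j(u)=e^{-\om(u,ju)/4}$. Then $W(p_j)$ is the orthogonal projector onto a line, called the vacuum line of $j$. Two vacuum lines are never orthogonal, because
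\[ \op{tr}W(p_j)W(p_{j'})=(2\pi)^{-n}\int p_j\,p_{j'}>0. \]
The preimage of the unitary group of $j$ acts on the vacuum line by a character whose square is $\det^{\pm1}$.

\subsection{Prequantum and half-form lifts}

Fix a compatible almost complex structure on $M$. We lift it to $N$, and denote by $d$ the corresponding Riemannian distance. Since $H_2(N,\Z)=\pi_2(M)$, we have $\om=d\lambda$ on $N$ and $c_1(N)=0$. So the symplectic frame bundle $P$ of $N$ has a metaplectic double cover $\hat P$.

Let $\mathcal S\to N$ be the associated bundle of symplectic spinors \cite{Ko}. Its fiber $\mathcal S_x$ carries the Schr\"odinger representation $W_x$ of $T_xN$ and contains the vacuum line $\ell_x$. The Hermitian line bundle $\delta=\ell^*$ is a square root of the canonical bundle or of its dual. We give it the connection induced by a unitary connection on the canonical bundle of $M$.

Let $g$ be a $C^1$ symplectomorphism of $N$. By Stokes' theorem, $g^*\lambda-\lambda$ has no periods, so
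\begin{equation}\label{eq:S}
g^*\lambda-\lambda=dS_g
\end{equation}
for a $C^1$ function $S_g$, unique up to a constant. The group $\pi_1(P)$ is cyclic, so $\hat P$ is the only connected double cover of $P$. Hence the automorphism of $P$ induced by $g$ has exactly two lifts $\hat g$ to $\hat P$.

The triples $(g,S_g,\hat g)$ form a group $\mathcal G$, with $S_{gh}=S_g\circ h+S_h$. It is a central extension by $\R\times\Z/2$ of the group of $C^1$ symplectomorphisms of $N$. We will write $g$ for the whole triple.

Let $\hat\La\subset\mathcal G$ be the preimage of $\La$ and let $G\subset\mathcal G$ be the centralizer of $\hat\La$.

\begin{lm}\label{lm:comm}
If $g,h\in\mathcal G$ act on $N$ by maps commuting with $\La$, then $[g,h]\in G$.
\end{lm}

\begin{proof}
Fix $\ga\in\hat\La$. On the group of such elements, the map $g\mapsto[g,\ga]$ takes central values. So it is a homomorphism to an abelian group, and it is trivial on commutators.
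\end{proof}

Each $g\in\mathcal G$ defines unitary maps $\hat g_x:\mathcal S_x\to\mathcal S_{gx}$. Let $b_g(x):\ell_x\to\ell_{gx}$ be $\hat g_x$ followed by the orthogonal projection onto $\ell_{gx}$. This map depends continuously on $x$, and it is invertible because $\hat g_x\ell_x$ is a vacuum line. The {\em half-form lift} of $g$ is its inverse transpose
\[ \nu_g(x):\delta_x\to\delta_{gx}. \]
Define a nowhere vanishing continuous function $c_{g,h}$ on $N$ by
\begin{equation}\label{eq:c}
b_g(hx)\,b_h(x)=c_{g,h}(ghx)\,b_{gh}(x).
\end{equation}

Let $\Hilb=L^2(N,\delta)$. For any real $k\geqslant1$, set
\[ (V_k(g)\psi)(gx)=e^{ikS_g(x)}\,\nu_g(x)\,\psi(x). \]
Assume that $g,h\in G\cup\hat\La$. Then $|\nu_g|$ is $\La$-invariant, so $V_k(g)$ and its inverse are bounded on $\Hilb$, uniformly in $k$. From $b_{g^{-1}}(gx)=b_g(x)^*$ and \eqref{eq:c} we get
\begin{equation}\label{eq:V}
V_k(g)^*=V_k(g^{-1}),\qquad V_k(g)V_k(h)=c_{g,h}^{-1}\,V_k(gh).
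\end{equation}
An element $\ga\in\hat\La$ preserves $\ell$, so $c_{g,\ga}=c_{\ga,g}=1$. Thus $V_k(\ga)$ is unitary and commutes with $V_k(g)$ for all $g\in G$. Moreover $\nu_\ga$ preserves the connection of $\delta$.

\section{Quantization with a real parameter}\label{sec:quant}

In this section, we compress the operators $V_k(g)$ with an approximate Bergman projector. Only the leading order of the calculus is needed.

\subsection{Symbols}

A {\em symbol} is a continuous $\La$-invariant function $f$ on $TN$ such that $|f(x,u)|\leqslant Ce^{-c|u|^2}$ for some $C,c>0$. Symbols are multiplied fiberwise by \eqref{eq:twisted}. An element $g\in G$ acts on them by $(g_*f)(gx,T_xg\,u)=f(x,u)$.

Fix $r>0$ smaller than the injectivity radius. When $d(x,y)<r$, let $\mathcal T_k(y,x):\delta_x\to\delta_y$ be the parallel transport along the shortest geodesic from $x$ to $y$, multiplied by $\exp(ik\int_x^y\lambda)$, the integral being taken along the same geodesic. Let $\Op_k(f)$ be the operator on $\Hilb$ whose kernel is
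\[ \Bigl(\frac k{2\pi}\Bigr)^n f\bigl(x,\sqrt k\,\exp_x^{-1}y\bigr)\,\mathcal T_k(y,x) \]
for $d(x,y)<r$, and zero otherwise. By \eqref{eq:S}, it commutes with $V_k(\ga)$ for all $\ga\in\hat\La$.

Since $M$ is compact, for fixed $c,R>0$ we have
\begin{equation}\label{eq:gauss}
\int_{d(x,y)\leqslant R}e^{-ck\,d(x,y)^2}\,d\mu(y)=\bigo(k^{-n})
\end{equation}
uniformly in $x$. So $\|\Op_k(f)\|=\bigo(1)$ by the Schur test.

We call a family of operators $(R_k)$ {\em negligible} if its kernels vanish when $d(x,y)$ exceeds a fixed constant, and are bounded by $\ep_k\,k^ne^{-ck\,d(x,y)^2}$ with $c>0$ and $\ep_k\to0$. Denote by $\|\cdot\|_2$ the Hilbert-Schmidt norm, and identify functions with multiplication operators. By \eqref{eq:gauss}, a negligible family satisfies
\begin{equation}\label{eq:negl}
\|R_k\|\to0,\qquad\|R_k\varphi\|_2=o(k^{n/2})\quad\text{for }\varphi\in L^2\cap L^\infty(N).
\end{equation}

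\begin{prop}\label{prop:calculus}
For any symbols $f,f'$ and any $g\in G$, the families
\[ \Op_k(f)\Op_k(f')-\Op_k(f\tw f'),\qquad V_k(g)\Op_k(f)V_k(g)^{-1}-\Op_k(g_*f) \]
are negligible.
\end{prop}

The proof is given in Section \ref{sec:calculus}.

\subsection{The quantum operators}

Let $p(x,u)=e^{-|u|^2/4}$ and $\Pi_k=\Op_k(p)$. This operator is self-adjoint, and $\Pi_k^2-\Pi_k$ is negligible because $p\tw p=p$. For $g\in G$, set
\[ U_k(g)=\Pi_k\,V_k(g)\,\Pi_k. \]
We say that an operator $B$ has {\em propagation at most} $R$ if $\one_XB\one_{X'}=0$ whenever $d(X,X')>R$.

\begin{thm}\label{th:quant}
For any $g,h\in G$, the following holds.
\begin{enumerate}
\item $\|U_k(g)\|=\bigo(1)$, $U_k(g)^*=U_k(g^{-1})$, and $\|U_k(g)U_k(h)-U_k(gh)\|\to0$ as the real number $k$ tends to infinity.
\item $U_k(g)$ commutes with $V_k(\ga)$ for all $\ga\in\hat\La$, and its propagation is bounded independently of $k$.
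\item For any bounded measurable $Y\subset N$, the operator $U_k(g)\one_Y$ is compact and depends norm continuously on $k$.
\end{enumerate}
\end{thm}

\begin{proof}
The bound and the formula for the adjoint follow from those for $V_k(g)$. At the point $z=ghx$, the symbols $p$, $g_*p$ and $(gh)_*p$ are sent by $W_z$ to the orthogonal projectors $P_0,P_1,P_2$ onto the lines $\ell_z$, $\hat g\ell_{hx}$ and $\hat g\hat h\ell_x$. For $v\in\ell_x$, we have
\[ P_0P_1\,\hat g\hat hv=b_g(hx)b_h(x)v,\qquad P_0\,\hat g\hat hv=b_{gh}(x)v. \]
So $P_0P_1P_2=c_{g,h}(z)P_0P_2$, that is
\[ p\tw g_*p\tw(gh)_*p=c_{g,h}\cdot\bigl(p\tw(gh)_*p\bigr). \]
Write $\approx$ for equality up to $o(1)$ in operator norm. By Proposition \ref{prop:calculus} and \eqref{eq:V},
\begin{align*}
U_k(g)U_k(h)&\approx\Op_k\bigl(p\tw g_*p\tw(gh)_*p\bigr)V_k(g)V_k(h)\\
&=\Op_k\bigl(p\tw(gh)_*p\bigr)V_k(gh)\approx U_k(gh).
\end{align*}

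For the second assertion, each factor of $U_k(g)$ commutes with $V_k(\ga)$. The propagation is at most $2r+\sup_x d(x,gx)$, which is finite because $g$ commutes with $\La$.

Finally, for bounded $Y$, the operators $\Pi_k\one_Y$ and $V_k(g)\one_Y$ are norm continuous in $k$, and their ranges consist of sections supported in a fixed bounded set. The first one is Hilbert-Schmidt. The third assertion follows.
\end{proof}

\subsection{Observables}

For $\varphi\in L^2\cap L^\infty(N)$, set $J_k\varphi=(2\pi/k)^{n/2}\,\Pi_k\varphi$. This is a Hilbert-Schmidt operator on $\Hilb$. We write $\sim$ for equality up to $o(1)$ in Hilbert-Schmidt norm.

\begin{prop}\label{prop:egorov}
We have $\|J_k\varphi\|_2\to\|\varphi\|_{L^2}$ and $(J_k\varphi)^*\sim J_k\con\varphi$. For any $g\in G$,
\[ U_k(g)\,(J_k\varphi)\,U_k(g)^*\sim J_k(\varphi\circ g^{-1}). \]
\end{prop}

\begin{proof}
The function
\[ (2\pi/k)^n|\Pi_k(y,x)|^2=(k/2\pi)^ne^{-k\,d(x,y)^2/2}\,\one_{d(x,y)<r} \]
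is a symmetric approximate identity: its integral in $y$ tends to $1$ uniformly in $x$. This gives the first claim. Its integral against $|\varphi(x)-\varphi(y)|^2$ tends to zero when $\varphi$ is continuous with compact support, hence for all $\varphi\in L^2$ by density. This gives the second claim, which also reads $J_k\varphi\sim(2\pi/k)^{n/2}\varphi\,\Pi_k$.

By \eqref{eq:negl}, $\Pi_kJ_k\varphi\sim J_k\varphi$. Taking adjoints, $(J_k\varphi)\Pi_k\sim J_k\varphi$. With $\varphi'=\varphi\circ g^{-1}$ we have $V_k(g)\varphi=\varphi'V_k(g)$, so
\[ U_k(g)J_k\varphi\sim(2\pi/k)^{n/2}\,\Pi_kV_k(g)\varphi\,\Pi_k=(J_k\varphi')V_k(g)\Pi_k\sim(J_k\varphi')U_k(g). \]
It remains to multiply on the right by $U_k(g)^*$ and to use that $U_k(g)U_k(g)^*\approx\Pi_k$.
\end{proof}

\section{Varying the Planck constant}\label{sec:deform}

In this section, $\La$ is exact and $\Ga$ is a Kazhdan subgroup of $G$. We show that only finitely many irreducible representations of $\Ga$ can carry asymptotically invariant Hilbert-Schmidt operators.

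\subsection{Kazhdan projections}

Let $C^*(\Ga)$ be the full $C^*$-algebra of $\Ga$. We use two classical consequences of property (T), see \cite{AW,Va,Wa} and \cite[Chapter 17]{BO}.
\begin{itemize}
\item[-] There is a projection $q\in C^*(\Ga)$ which acts in every unitary representation as the projector onto the invariant vectors. It is a norm limit of finitely supported symmetric probability measures.
\item[-] For each $s\in\N$, there are finitely many irreducible unitary representations of dimension at most $s$. A central projection $z_s\in C^*(\Ga)$ acts in every unitary representation as the projector onto the sum of their isotypic components. The algebra $z_sC^*(\Ga)$ is finite dimensional.
\end{itemize}

Extend $U_k$ linearly to $\C\Ga$. For any sequence $k_i\to\infty$, Theorem \ref{th:quant} shows that the $U_{k_i}$ define a $*$-representation of $\C\Ga$ on an ultrapower of $\Hilb$. It is the sum of a unitary representation of $\Ga$ and a zero representation, so it extends to $C^*(\Ga)$. Consequently
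\begin{equation}\label{eq:limsup}
\limsup_{k\to\infty}\|U_k(a)\|\leqslant\|a\|_{C^*(\Ga)},\qquad a\in\C\Ga.
\end{equation}
The same argument gives
\begin{equation}\label{eq:limsup2}
\limsup_{l,k\to\infty}\Bigl\|\sum_ga(g)\,U_l(g)\otimes\con{U_k(g)}\Bigr\|\leqslant\|a\|_{C^*(\Ga)},
\end{equation}
where no relation is imposed between $l$ and $k$. We identify $\Hilb\otimes\con\Hilb$ with the space of Hilbert-Schmidt operators, so that $A\otimes\con B$ sends $T$ to $ATB^*$.

\subsection{Two norm estimates}

In the first lemma, functions on $N$ act on the second factor of $\Hilb\otimes\con\Hilb$, and propagation refers to this action.

\begin{lm}\label{lm:local}
For any $R>0$, there is a bounded measurable set $Y\subset N$ with the following property. Let $k\geqslant1$ and let $B$ be a bounded operator on $\Hilb\otimes\con\Hilb$, of propagation at most $R$, commuting with $1\otimes\con{V_k(\ga)}$ for all $\ga\in\hat\La$. Then $\|B\one_Y\|\geqslant0.9\,\|B\|$.
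\end{lm}

\begin{proof}
Let $\Delta$ be a bounded Borel fundamental domain for $\La$. The block $\one_{\ga\Delta}B^*B\one_{\ga'\Delta}$ vanishes unless $\ga^{-1}\ga'$ belongs to a finite set $E$, which depends only on $R$. Apply \eqref{eq:A} with $\eta=1/(10|E|)$, and set
\[ Y=(E')^{-1}\Delta,\qquad\chi_\beta=\sum_{\ga\in\La}\zeta_\ga(\beta)\,\one_{\ga\Delta},\quad\beta\in\La. \]
Then $\sum\chi_\beta^2=1$ and $\chi_\beta$ vanishes outside $\beta Y$. The commutation hypothesis gives $\|B\one_{\beta Y}\|=\|B\one_Y\|$, so
\[ 0\leqslant\sum_\beta\chi_\beta B^*B\chi_\beta\leqslant\|B\one_Y\|^2. \]
The blocks of this sum are those of $B^*B$ multiplied by $\langle\zeta_\ga,\zeta_{\ga'}\rangle$. Its difference with $B^*B$ thus consists of $|E|$ block diagonals, each of norm at most $\eta\|B\|^2$. Hence $\|B\one_Y\|^2\geqslant0.9\,\|B\|^2$.
\end{proof}

\begin{lm}\label{lm:rank}
Let $m$ be a finitely supported probability measure on $\Ga$ with $\|m-q\|\leqslant\ep$. Let $\sigma$ be a unitary representation of $\Ga$ with $\sigma(z_s)=0$. Then for any $D\times D$ matrices $K_g$ of norm at most one,
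\[ \Bigl\|\sum_gm(g)\,\sigma(g)\otimes K_g\Bigr\|^2\leqslant\ep+\sqrt{D/s}. \]
\end{lm}

\begin{proof}
Let $\xi,\eta$ be unit vectors, viewed as operators from $\C^D$ to the space of $\sigma$. Then $\alpha=\xi\xi^*$ and $\beta=\eta\eta^*$ are positive, of trace one and of rank at most $D$. Set $\alpha_g=\sigma(g)\alpha\sigma(g)^*$. By the polar decomposition and the H\"older inequality with exponents $4,2,4$,
\[ |\langle(\sigma(g)\otimes K_g)\xi,\eta\rangle|\leqslant\|\beta^{1/2}\alpha_g^{1/2}\|_1\leqslant\|\beta^{1/4}\alpha_g^{1/4}\|_2=\bigl(\op{tr}\alpha_g^{1/2}\beta^{1/2}\bigr)^{1/2}. \]
By the Cauchy-Schwarz inequality, it is enough to bound
\[ \sum_gm(g)\op{tr}\alpha_g^{1/2}\beta^{1/2}\leqslant\ep+\|X\|_2,\qquad X=(\sigma\otimes\con\sigma)(q)\,\alpha^{1/2}. \]
The operator $X$ is a limit of convex combinations of the $\alpha_g^{1/2}$. So it is positive, with trace at most $\op{tr}\alpha^{1/2}\leqslant\sqrt D$. It commutes with $\sigma$, so each of its non-zero eigenvalues has multiplicity larger than $s$. Thus $\|X\|\leqslant\sqrt D/s$ and $\|X\|_2^2\leqslant D/s$.
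\end{proof}

\subsection{Invariant operators}

Fix a free ultrafilter on the positive integers. Let $\mathcal K$ be the corresponding ultrapower of $\Hilb\otimes\con\Hilb$. Its elements are represented by sequences $T=(T_l)$ of operators with bounded Hilbert-Schmidt norms. As above, the formula $\mathrm L(g)T=(U_l(g)T_l)$ defines a $*$-representation $\mathrm L$ of $C^*(\Ga)$. We set $\mathrm R(a)T=(\mathrm L(a)T^*)^*$, so that $\mathrm R(g)T=(T_lU_l(g)^*)$. The operators $\mathrm L(a)$ and $\mathrm R(a')$ commute.

\begin{thm}\label{th:finite_type}
There exists $s\in\N$ such that every $T\in\mathcal K$ fixed by the operators $\mathrm L(g)\mathrm R(g)$, $g\in\Ga$, satisfies $\mathrm L(z_s)T=T$.
\end{thm}

\begin{proof}
Below, $\ep>0$ is a sufficiently small absolute constant, and all the constants in $\bigo(\ep)$ are absolute. The order of the choices matters.

\medskip
\noindent{\em Step 1: choice of $s$.} Choose a finitely supported symmetric probability measure $m$ with $\|m-q\|\leqslant\ep$. Introduce the self-adjoint operators
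\[ M_{l,k}=\sum_gm(g)\,U_l(g)\otimes\con{U_k(g)}. \]
By Theorem \ref{th:quant}, \eqref{eq:limsup} and \eqref{eq:limsup2}, there is $k_0$ such that for all real $l,k\geqslant k_0$ and all $g\in\op{supp}m$,
\begin{equation}\label{eq:M}
\|U_k(g)\|\leqslant1+\ep,\qquad\|M_{l,k}^2-M_{l,k}\|=\bigo(\ep).
\end{equation}
Let $R$ bound the propagation of the $U_k(g)$ for $g\in\op{supp}m$, and let $Y$ be given by Lemma \ref{lm:local}. The finitely many operators $K_g=\con{U_{k_0}(g)\one_Y}$, $g\in\op{supp}m$, are compact. So there is an orthogonal projector $Q$ of finite rank $D\geqslant1$ such that
\begin{equation}\label{eq:Q}
\|K_g-QK_gQ\|\leqslant\ep,\qquad g\in\op{supp}m.
\end{equation}
We take $s=16D$.

\medskip
\noindent{\em Step 2: a gap.} Choose a self-adjoint $a\in\C\Ga$ with $\|a-(1-z_s)\|\leqslant\ep$. Since $1-z_s$ is a central projection, \eqref{eq:limsup} shows that for all sufficiently large $l$ and all $g\in\op{supp}m$,
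\begin{gather*}
\|U_l(a)\|\leqslant1+2\ep,\qquad\|U_l(a)^2-U_l(a)\|=\bigo(\ep),\\
\|[U_l(a),U_l(g)]\|=\bigo(\ep).
\end{gather*}
Fix such an $l\geqslant k_0$, and let $k\geqslant k_0$ be arbitrary. Set $A_l=U_l(a)\otimes1$ and $B_{l,k}=A_lM_{l,k}$. By \eqref{eq:M}, we have $\|[A_l,M_{l,k}]\|=\bigo(\ep)$ and
\[ B_{l,k}^*B_{l,k}=M_{l,k}A_l^2M_{l,k}=B_{l,k}+\bigo(\ep). \]
Thus $\|B_{l,k}\|^2=\|B_{l,k}\|+\bigo(\ep)$, so that $\|B_{l,k}\|\notin[0.1,0.9]$.

Lemma \ref{lm:local} applies to $B_{l,k}$ with the set $Y$ of Step 1, because $A_l$ acts only on the first factor. So the function
\[ \theta_l(k)=\|B_{l,k}(1\otimes\one_Y)\|,\qquad k\geqslant k_0, \]
takes no value in $[0.1,0.8]$. It is continuous by Theorem \ref{th:quant}. Therefore
\begin{equation}\label{eq:transport}
\|B_{l,l}\|>0.9\quad\Longrightarrow\quad\theta_l(k_0)>0.8.
\end{equation}

\medskip
\noindent{\em Step 3: the value at $k_0$.} Let $U$ be the representation of $C^*(\Ga)$ defined by the $U_l$ on the ultrapower of $\Hilb$. Its restriction $\sigma$ to the range of $U(1-z_s)$ is unitary and satisfies $\sigma(z_s)=0$. Norms of $D\times D$ operator matrices pass to the limit along the ultrafilter. So by \eqref{eq:Q} and the choice of $a$,
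\begin{align*}
\lim_l\theta_l(k_0)&=\lim_l\Bigl\|\sum_gm(g)\,U_l(a)U_l(g)\otimes K_g\Bigr\|\\
&\leqslant\Bigl\|\sum_gm(g)\,\sigma(g)\otimes QK_gQ\Bigr\|+\bigo(\ep).
\end{align*}
By Lemma \ref{lm:rank}, this is at most $(1+\ep)(\ep+\frac14)^{1/2}+\bigo(\ep)<0.8$. Comparing with \eqref{eq:transport}, we obtain
\begin{equation}\label{eq:small}
\lim_l\|B_{l,l}\|\leqslant0.9.
\end{equation}

\medskip
\noindent{\em Step 4: conclusion.} Let $T$ be as in the statement. Taking $g=1$ shows that $T$ is fixed by the projector $\mathrm L(1)$. So
\[ T'=T-\mathrm L(z_s)T=\mathrm L(1-z_s)T. \]
Since $z_s$ is central, $T'$ is fixed by all the $\mathrm L(g)\mathrm R(g)$. The operator defined on $\mathcal K$ by the sequence $(B_{l,l})$ thus sends $T'$ to $\mathrm L(a)T'$, which has norm at least $(1-\ep)\|T'\|$. By \eqref{eq:small}, $T'=0$.
\end{proof}

\section{Finiteness of the actions}\label{sec:proofs}

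Recall that a Kazhdan group is finitely generated, that its abelianization is finite, and that its quotients and finite index subgroups are Kazhdan groups \cite{BHV}. The following lemma takes care of the ambiguities in the lifts.

\begin{lm}\label{lm:central}
Let $H$ be a central extension of a Kazhdan group $\Ga$. Then the derived group $H'$ is a Kazhdan group, and its image has finite index in $\Ga$.
\end{lm}

\begin{proof}
The derived groups $\Ga'$ and $\Ga''$ have finite index in $\Ga$. So $H/H''$ is a central extension of a finite group, and by Schur's theorem its derived group $H'/H''$ is finite. Thus $H'$ is a central extension of $\Ga'$ with finite abelianization. Such a group has property (T) by Serre's theorem \cite[Theorem 1.7.11]{BHV}.
\end{proof}

\subsection{Actions with an invariant set}

\begin{proof}[Proof of Theorem \ref{th:criterion}]
Consider the preimage of the given group in $\mathcal G$. By Lemmas \ref{lm:comm} and \ref{lm:central}, its derived group is a Kazhdan subgroup of $G$, and it projects onto a subgroup of finite index. We now call it $\Ga$. It suffices to show that it acts on $N$ through a finite group.

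By Proposition \ref{prop:egorov}, the map $\varphi\mapsto(J_l\varphi)$ extends from $L^\infty(F)$ to an isometry $J:L^2(F)\to\mathcal K$ such that
\[ J(\varphi\circ g^{-1})=\mathrm L(g)\mathrm R(g)J\varphi,\qquad(J\varphi)^*=J\con\varphi. \]
As $F$ is invariant, Theorem \ref{th:finite_type} gives $\mathrm L(z_s)J\one_F=J\one_F$. For $\varphi\in L^\infty(F)$, we obtain $J\varphi$ by multiplying $J\one_F$ on the right by $\varphi$, an operation which commutes with $\mathrm L$. So $\mathrm L(z_s)J=J$, and by taking adjoints $\mathrm R(z_s)J=J$. Hence
\[ J(\varphi\circ g^{-1})=\mathrm L(gz_s)\mathrm R(gz_s)J\varphi. \]
The algebra $z_sC^*(\Ga)$ is finite dimensional. So the operators $\varphi\mapsto\varphi\circ g^{-1}$ of $L^2(F)$ span a space of some finite dimension $t$.

It follows that almost every orbit in $F$ has at most $t$ points. Otherwise we could find $g_0,\ldots,g_t\in\Ga$ and a set $X\subset F$ of positive measure such that the $g_iX$ are disjoint, and the corresponding $t+1$ operators would be linearly independent.

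Let $\Ga_0$ be the intersection of all the subgroups of $\Ga$ of index at most $t$. It has finite index and fixes almost every point of $F$. At a Lebesgue density point of its fixed set, all its elements have the identity as differential. Now $\Ga_0$ is finitely generated and $\op{Hom}(\Ga_0,\R)=0$. By Thurston's stability theorem \cite{Th}, a $C^1$ action of such a group on a connected manifold is trivial if it has a fixed point with trivial differential. So $\Ga_0$ acts trivially on $N$.
\end{proof}

\subsection{Existence of invariant sets}

\begin{lm}\label{lm:haagerup}
Assume that $\La$ is poly-Haagerup. Then any Kazhdan group $\Ga$ of measure preserving homeomorphisms of $N$ commuting with $\La$ preserves a set of finite positive measure.
\end{lm}

\begin{proof}
We argue by descending induction along the subnormal series, starting from $N/\La=M$. Let $\La_0\triangleleft\La_1$ be two consecutive terms and let $H=\La_1/\La_0$. Assume that $N/\La_1$ contains an invariant set of finite positive measure, and let $X$ be its preimage in $N/\La_0$. The group $H$ acts freely on $X$, commutes with $\Ga$, and has a fundamental domain $X_0$ of finite measure.

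Let $\pi$ be a representation of $H$ on a separable space, as in the definition of the Haagerup property. The group $\Ga$ acts unitarily on the space of $H$-equivariant maps from $X$ to the space of $\pi$ which are square integrable on $X_0$. If $\varphi_v$ is the equivariant map equal to $v$ on $X_0$, then
\[ \|\varphi_v\circ g-\varphi_v\|^2=\sum_{h\in H}\mu(X_0\cap g^{-1}hX_0)\,\|\pi(h)v-v\|^2. \]
By dominated convergence, this tends to zero along a sequence of almost invariant unit vectors $v$. Property (T) then gives a non-zero equivariant map $\varphi$ which is $\Ga$-invariant.

Choose $v\neq0$ in its essential range. The set $F=\{\|\varphi-v\|<\|v\|/2\}$ is $\Ga$-invariant and has positive measure. If $x$ and $hx$ both belong to $F$, then $\op{Re}\langle\pi(h)v,v\rangle>\|v\|^2/2$. Only finitely many $h$ satisfy this inequality, so $F$ has finite measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
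After passing to a subgroup of finite index, we may assume that the outer action on $\pi_1(M)$ is trivial. Each element then has a lift to $N$ commuting with $\La$, unique up to the center $Z$ of $\La$. These lifts form a central extension of the image of $\Ga$ in $\op{Diff}^1(M)$. By Lemma \ref{lm:central}, its derived group is a Kazhdan group, which projects onto a subgroup of finite index. It is finite by Lemma \ref{lm:haagerup} and Theorem \ref{th:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lattice}]
If $\La$ is elementary, Theorem \ref{th:main} applies. Otherwise its center $Z$ is finite. As in the previous proof, we may assume that the outer action is trivial, and it suffices to find a set of finite positive measure invariant under the lifts. The lattice $\Ga$ acts on $N/Z$, and this action is described by a measurable cocycle $\Ga\times M\to\La/Z$.

Let $H$ be the simple Lie group containing $\Ga$. By a theorem of Adams \cite{Ad}, a cocycle over an ergodic probability preserving action of $H$, with values in a hyperbolic group, is cohomologous to one with values in a finite subgroup. For almost every ergodic component $\mu'$ of the Liouville measure of $M$, apply this to the induced action and cocycle. We find that the representation of $H$ induced from $L^2(M,\mu';\ell^2(\La/Z))$ has a non-zero invariant vector. So this last space has a non-zero $\Ga$-invariant vector \cite[Theorem E.3.1]{BHV}.

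The direct integral of these spaces is $L^2(N/Z)$, which therefore contains a non-zero invariant function. The preimage in $N$ of a suitable superlevel set of its modulus is the required set.
\end{proof}

\section{Proof of Proposition \ref{prop:calculus}}\label{sec:calculus}

The four operators in the statement have bounded propagation, and their kernels are $\bigo(k^ne^{-ck\,d^2})$ for some $c>0$. For the product, this follows from \eqref{eq:gauss} and the triangle inequality. For the conjugate, it holds because $g$ is bi-Lipschitz and $|\nu_g|^{\pm1}$ is bounded.

So it suffices to prove that for each fixed $R$, the kernels to be compared differ by $o(k^n)$ uniformly on $\{d\leqslant R/\sqrt k\}$. The required bound then holds with $c/2$ in place of $c$. All the estimates below are uniform in the base point, because the data are invariant under $\hat\La$ and $M$ is compact.

We start with a remark. Work in normal coordinates centered at some point, and consider $C^1$ paths $\kappa:[0,1]\to N$, depending on $k$, such that
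\[ \sqrt k\,\kappa(t)=(1-t)v+tw+o(1) \]
in the $C^1$ topology, with $v,w$ bounded. The cone $(\tau,t)\mapsto\tau\kappa(t)$ has symplectic area
\begin{equation}\label{eq:cone}
\int_0^1\!\!\int_0^1\tau\,\om_{\tau\kappa(t)}\bigl(\kappa(t),\dot\kappa(t)\bigr)\,d\tau\,dt=\frac1{2k}\,\om(v,w)+o(k^{-1}).
\end{equation}

Consider first the product. Write $y=\exp_x(v/\sqrt k)$ and $z=\exp_x(w/\sqrt k)$, and apply \eqref{eq:cone} to the geodesic from $y$ to $z$. The curvature of $\delta$ is bounded, so Stokes' theorem gives, for bounded $v$ and $w$,
\[ \mathcal T_k(z,y)\mathcal T_k(y,x)=\bigl(e^{\frac i2\om(v,w)}+o(1)\bigr)\mathcal T_k(z,x). \]
Moreover $f(y,\sqrt k\exp_y^{-1}z)=f(x,w-v)+o(1)$ and $d\mu(y)=k^{-n}(1+o(1))\,dv$. The region where $v$ is large is controlled by the Gaussian decay of $f'$. Hence the kernel of $\Op_k(f)\Op_k(f')$ at $(z,x)$ is
\[ \Bigl(\frac k{2\pi}\Bigr)^n\bigl((f\tw f')(x,w)+o(1)\bigr)\mathcal T_k(z,x), \]
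which proves the first claim.

For the second one, let $y=\exp_x(u/\sqrt k)$ with $u$ bounded. Since $g$ preserves $\mu$, the kernel of $V_k(g)\Op_k(f)V_k(g)^{-1}$ at $(gy,gx)$ is
\begin{equation}\label{eq:conj}
\Bigl(\frac k{2\pi}\Bigr)^nf(x,u)\,e^{ik(S_g(y)-S_g(x))}\,\nu_g(y)\,\mathcal T_k(y,x)\,\nu_g(x)^{-1}.
\end{equation}
Let $\kappa$ be the image under $g$ of the geodesic from $x$ to $y$. As $g$ is $C^1$, the remark applies to $\kappa$ at the point $gx$, with $v=0$ and $w=T_xg\,u$. So by \eqref{eq:S} and \eqref{eq:cone},
\[ S_g(y)-S_g(x)+\int_x^y\lambda=\int_\kappa\lambda=\int_{gx}^{gy}\lambda+o(k^{-1}). \]
By continuity of $\nu_g$, the expression \eqref{eq:conj} is therefore equal to
\[ \Bigl(\frac k{2\pi}\Bigr)^n\bigl(f(x,u)+o(1)\bigr)\mathcal T_k(gy,gx). \]
Finally $\sqrt k\exp_{gx}^{-1}(gy)=T_xg\,u+o(1)$, so this is the kernel of $\Op_k(g_*f)$ up to $o(k^n)$. \qed

\appendix

\section{Appendix: rotations of $\C^5$}

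The group $\Ga=\op{SO}_5(\Z[1/5])$ is a Kazhdan group, dense in $\op{SO}(5)$ \cite{Ma}. The harmonic polynomials of degree $i$ in five variables form an irreducible representation $\tau_i$ of $\Ga$, whose dimension tends to infinity with $i$. It does not occur among the polynomials of smaller degree.

Let $\Ga$ act on $\C^5$, with the primitive $\lambda=\frac12\om(x,dx)$. The balls are invariant sets of finite measure. We can take $S_g=0$, $\nu_g=1$ and $r=\infty$. Then
\[ \Pi_k(y,x)=\Bigl(\frac k{2\pi}\Bigr)^5\exp\Bigl(\frac k2\,\con x\cdot y-\frac k4\bigl(|x|^2+|y|^2\bigr)\Bigr) \]
is the Bargmann projector, and $U_k$ is the natural representation on its range. Each $\tau_i$ is present for every $k$, as the gap argument predicts. However, the states of degree $i$ concentrate near the sphere $|x|^2=2i/k$ when $i$ is large. At a fixed level $k_0$, the large components thus lie far from the origin. There is no cocompact deck group to bring them back, and Lemma \ref{lm:local} has no analogue.

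Now let $\Ga$ act on $\mathbb{CP}^4$. This is a faithful Hamiltonian action on a closed manifold. The quantum space at level $k$ consists of the polynomials of degree $k$, so it contains $\tau_k$, which is absent from all the lower levels. Here the area of the lines forces $k$ to be an integer, and the continuity argument leading to \eqref{eq:transport} is not available.

\end{document}
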